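\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A_\alpha}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\mathbf e}

\title[Ten Martini Problem for Landau bands]{The Ten Martini Problem for Landau Bands of Periodic Magnetic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a small, rapidly decaying perturbation of Harper's operator,
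of infinite range in both lattice directions, reduces at each energy to a
Type~I Schr\"odinger operator. From this we obtain, at every irrational
flux, Cantor spectrum in Landau bands of the continuum Schr\"odinger
operator with a constant magnetic field and a periodic potential. For the
square cosine potential of arbitrary strength, a set of Landau bands of
density one consists of Cantor sets of measure zero. For the anisotropic
cosine potential, all labelled gaps are open in such a set of bands.
\end{abstract}
\maketitle

\section{Introduction}
An electron in a planar crystal and a constant magnetic field $B>0$ is
described by
\[
H=(-i\nabla-\mathbf A)^2+V\quad\text{on }L^2(\R^2),
\qquad \operatorname{curl}\mathbf A=B,
\]
where $V$ is real and $\Z^2$-periodic. The flux through a unit cell is
$B/2\pi$, and we put $\alpha=2\pi/B$. For $V=0$ the spectrum consists of
the Landau levels $(2n+1)B$, $n\geq0$. The potential broadens them, and we
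call
\[
\Sigma_n=\sigma(H)\cap[2nB,(2n+2)B]
\]
the $n$-th \emph{Landau band}. In a spectral gap, the integrated density of
states $N_H$ takes a value in $\Z+\frac B{2\pi}\Z$.

Write $\e(t)=e^{2\pi it}$. For $f=\sum_{k\in\Z^2}\widehat f_k\e(k\cdot x)$
let $\|f\|_\rho=\sum_k|\widehat f_k|e^{\rho|k|_1}$, where
$|k|_1=|k_1|+|k_2|$. We take
\begin{equation}\label{eq:V}
V(x)=\kappa\bigl(2\cos2\pi x_1+2\lambda\cos2\pi x_2+f(x)\bigr),
\qquad \kappa,\lambda\in\R\setminus\{0\},
\end{equation}
with $f$ real and $\widehat f_k=0$ for $|k|\leq1$. Up to a translation and an
additive constant, every potential with
$\widehat V_{(1,0)}\widehat V_{(0,1)}\neq0$ has this form. The case $f=0$ is
the model of Thouless--Kohmoto--Nightingale--den Nijs \cite{TKNN}. To first
order in $\kappa$, each of its Landau bands is governed by Harper's
operator
\[
h_\lambda=U+U^*+\lambda(W+W^*),\qquad U,W\text{ unitary},\quad UW=\e(\alpha)WU,
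\]
whose spectrum is that of the almost Mathieu operator.

The prediction that an irrational flux turns the bands of a crystal into
Cantor sets goes back to Azbel \cite{Az} and Hofstadter \cite{Ho}. For
$h_\lambda$ it is the Ten Martini Problem, solved by Avila--Jitomirskaya
\cite{AJ}. That solution does not decide the question for $H$. The terms
neglected in passing to $h_\lambda$ are larger than all but finitely many
of its gaps, and they have infinite range in both $U$ and $W$. We prove
the prediction for the following bands of $H$ itself, with no arithmetic
condition on the flux.

\begin{theorem}\label{thm:landau}
For every $\lambda\neq0$ there are $\rho,\delta>0$ with the following
property. Let $B/2\pi$ be irrational and let $V$ be as in \eqref{eq:V}.
Then $\Sigma_n$ is a Cantor set containing no eigenvalue of $H$ in each
of these cases:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
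\item \textup{(High bands.)} $f=0$, the numbers $\kappa$ and $B$ are
arbitrary, and $n$ lies outside a set of density zero depending on
$\kappa,\lambda,B$.
\item \textup{(Strong field.)} $\|f\|_\rho\leq\delta/2$, the numbers
$\kappa$ and $n$ are arbitrary, and $B\geq B_0(\kappa,\lambda,n)$.
\item \textup{(Weak potential.)} $n=0$,
$\|f\|_\rho\leq\frac12\delta e^{\pi^2/B}$, and
$|\kappa|\leq\kappa_0(B,\lambda)$, where $\kappa_0(B,\lambda)>0$.
\end{enumerate}
In all three cases the following also hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $V$ is invariant under rotation by $\pi/2$, then $\Sigma_n$ has
Lebesgue measure zero. Hence $H$ is purely singular continuous on
$\Sigma_n$.
\item If $|\lambda|\neq1$, then every element of $\Z+\frac B{2\pi}\Z$
strictly between $\frac{nB}{2\pi}$ and $\frac{(n+1)B}{2\pi}$ is the value
of $N_H$ on an open gap.
\end{enumerate}
\end{theorem}

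Case (c) includes every irrational flux when $f=0$, and every trigonometric
polynomial $f$ when the flux is small.

The lattice counterpart concerns an arbitrary band function near the
nearest-neighbor one. Put $T_k=\e(\alpha k_1k_2/2)W^{k_2}U^{k_1}$, so that
$T_k^*=T_{-k}$. The Peierls substitution assigns to a real periodic
function $\mathcal E$ the operator
$\operatorname{Op}_\alpha(\mathcal E)=\sum_k\widehat{\mathcal E}_kT_k$,
where $U,W$ are the magnetic translations on $\ell^2(\Z^2)$.

\begin{theorem}\label{thm:lattice}
For every $\lambda\neq0$ there are $\rho,\delta>0$ such that, if
\[
\|\mathcal E-2\cos2\pi\xi_1-2\lambda\cos2\pi\xi_2\|_\rho\leq\delta,
\]
then the spectrum of $\operatorname{Op}_\alpha(\mathcal E)$ is a Cantor
set for every irrational $\alpha$. It has measure zero if $\mathcal E$ is
invariant under rotation by $\pi/2$. If $|\lambda|\neq1$, every label in
$(\Z+\alpha\Z)\cap(0,1)$ is carried by an open gap.
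\end{theorem}

The neighborhood in Theorem~\ref{thm:lattice} does not depend on $\alpha$.
We do not treat all bands of all periodic potentials. For $|\lambda|=1$ we
prove that the gaps are dense, but not that each labelled gap is open.

\subsection{Earlier work and the new step}
For $h_\lambda$ itself, besides \cite{AJ}, the spectrum has measure zero
when $|\lambda|=1$ \cite{La,AK}, and all labelled gaps are open when
$|\lambda|\neq1$ \cite{AYZ}. For the gaps at critical coupling see
\cite{BF}. Cantor spectrum at every irrational flux is also known for
magnetic quantum graphs \cite{BGP,BHJ}, which reduce exactly to
nearest-neighbor models.

Rigorous reductions of $H$ to operators of Harper type are due to
Bellissard \cite{Be} and Helffer--Sj\"ostrand \cite{HS2}. The closest
predecessor of our theorems is the renormalization analysis of
Helffer--Sj\"ostrand \cite{HS1,HS2}. It gives a Cantor set of measure zero
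for small perturbations of $h_1$ with fourfold symmetry, and it applies to
the continuum operator. It requires all partial quotients of the frequency
to be large, a condition satisfied only on a Lebesgue null set. We know of
no earlier result on Cantor spectrum for $H$ that covers a set of fluxes of
positive measure.

Ge--Jitomirskaya--You \cite{GJY} proved Cantor spectrum at all irrational
frequencies for Type~I operators $U+U^*+v(W)$, a class that contains a
neighborhood of the cosine potential. At noncritical Type~I energies the
labelled gaps are open, by Li--Xu--Zhou \cite{LXZ} in the supercritical
case and by Li \cite{Li} and Ge \cite{Ge} in the subcritical case. For
supercritical energies beyond Type~I see \cite{GJY2,HSY}. In these works
only the dual operator has infinite range, and the Type~I proofs handle it
through the intrinsic center of Ge--Jitomirskaya \cite{GJ}. Operators of
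infinite range in both directions are studied in \cite{LWYZ}, where
localization and regularity of the density of states are proved at large
coupling and Diophantine frequency.

One step of our proof adapts the resolvent factorization of Li
\cite[Appendix~A]{Li}. There the complement of the center projection is
written as a kernel times the operator. The kernel is cut from two
exponentially shifted resolvents, one on each side of the diagonal, and it
serves to recover approximate solutions from their center components. We
apply the same cut to \emph{operators} in place of solutions. For
$h=h_\lambda-E$ it gives a bounded linear map $\K$ such that
\begin{equation}\label{eq:factor}
y=h\,\K y+\bigl(y_{-1}(W)U^{-1}+y_0(W)+y_1(W)U\bigr)
\end{equation}
for every rapidly decaying $y$, with suitable functions $y_{-1},y_0,y_1$.
No small divisors occur. As in the Weierstrass preparation theorem, this
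division can be iterated. It removes the whole long-range part of a
self-adjoint $a$ near $h$ by a congruence $a\mapsto g^*ag$. A gauge
transformation and a second congruence then lead to a Type~I Schr\"odinger
operator.

This operator changes with the energy, so its Cantor spectrum gives no
information on ours. Only properties of a single energy survive a
congruence, and we use two of them. A noncritical labelled energy is a gap
edge, by \cite{LXZ,Li,Ge}. At a critical energy the integrated density of
states is not Lipschitz, as we show by a pointwise version of Kotani
theory. A determinant identity tells which case occurs. Under fourfold
symmetry all spectral energies are critical, so that case does not depend on
\cite{LXZ,Li,Ge} for gap opening.

\subsection{Organization of the paper}
Section~2 fixes notation and states the results we quote. Section~3
carries out the reduction to a Type~I operator. Section~4 treats critical
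energies and proves Theorem~\ref{thm:lattice}, in a form that allows
nonlinear dependence on the energy. Section~5 constructs the effective
operator of a Landau band and proves Theorem~\ref{thm:landau}. The
factorization \eqref{eq:factor} is proved in the appendix.

\section{Preliminaries}
Throughout, $\alpha$ is irrational and $\T=\R/\Z$. For a function $u$ on
$\T$, or on a strip around it, put $u^\pm=u(\cdot\pm\alpha)$.

\subsection{The rotation algebra}
Let $\A$ be the $C^*$-algebra generated by $U$ and $W$. It is simple, so
spectra do not depend on the representation. Its unique tracial state is
$\tau(\sum t_kT_k)=t_0$, and it is faithful. We set
$\|\sum t_kT_k\|_\rho=\sum|t_k|e^{\rho|k|_1}$. The automorphism $\F$ given
by $\F U=W$, $\F W=U^{-1}$ satisfies $\F T_{(k_1,k_2)}=T_{(-k_2,k_1)}$.

We identify functions of $W$ with functions on $\T$ through $W=\e(x)$, so
that $Uu=u^+U$. For $x\in\T$, the representation $\pi_x$ on $\ell^2(\Z)$ is
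$(U\psi)_j=\psi_{j+1}$, $(W\psi)_j=\e(x+j\alpha)\psi_j$. For $a=a^*$, define
\[
N_a(t)=\tau\bigl(\mathbf 1_{(-\infty,t]}(a)\bigr)
=\int_\T\langle\delta_0,\mathbf 1_{(-\infty,t]}(\pi_xa)\delta_0\rangle\,dx,
\]
with the spectral projection taken in the tracial von Neumann closure of
$\A$. The element $a$ is invertible if and only if $N_a$ is constant near
$0$.

For nondecreasing functions $N_1,N_2$ defined near $0$, write
$N_1\approx N_2$ if there is $C\geq1$ such that $N_2(t)$ lies between
$N_1(t/C)$ and $N_1(Ct)$ for all small $|t|$. This is an equivalence
relation. It preserves the value at $0$, continuity at $0$, constancy on a
left or right neighborhood of $0$, and the Lipschitz property
$N(t)-N(0)=O(t)$.

\begin{lemma}\label{lem:inertia}
Let $a,a'\in\A$ be self-adjoint. If $a\leq a'$, then $N_a\geq N_{a'}$. If
$g\in\A$ is invertible, then $N_{g^*ag}\approx N_a$.
\end{lemma}

\begin{proof}
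If a projection $P$ satisfies $P(a-t)P\leq0$, its range meets that of
$\mathbf 1_{(t,\infty)}(a)$ trivially, so $\tau(P)\leq N_a(t)$. Therefore
\begin{equation}\label{eq:minmax}
N_a(t)=\max\{\tau(P):P(a-t)P\leq0\},
\end{equation}
which gives the first claim. The projection onto $g\operatorname{Ran}P$ has
the same trace as $P$, so \eqref{eq:minmax} also gives
$N_{g^*ag}(0)=N_a(0)$. Apply both facts to
$g^*ag-t=g^*(a-t(gg^*)^{-1})g$.
\end{proof}

For invertible $y\in\A$ let $\D(y)=\tau(\log|y|)$ be the logarithm of the
Fuglede--Kadison determinant \cite{FK}. It satisfies
\[
\D(yy')=\D(y)+\D(y'),\qquad
\D(1+y)=\Re\,\tau(\log(1+y))\quad\text{if }\|y\|_{\A}<1 .
\]
It vanishes on unitaries, is invariant under $\F$, and equals
$\int_\T\log|u|$ on a function $u$. The power series of the logarithm shows
that
\begin{equation}\label{eq:triangular}
\D(1+y)=0
\end{equation}
whenever $\|y\|_{\A}<1$ and $y$ contains only strictly positive, or only
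strictly negative, powers of $U$. The same holds with $W$ in place of $U$.

\subsection{Schr\"odinger cocycles}
For $v\in C^\omega(\T,\R)$ put $H_v=U+v+U^{-1}$, $N_v=N_{H_v}$, and
\[
S_z^v(x)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix}.
\]
Let $L_\varepsilon(z)$ be the Lyapunov exponent of
$S_z^v(\cdot+i\varepsilon)$ over the rotation by $\alpha$. The function
$N_v$ is continuous, and the Thouless formula
$L_0(z)=\int\log|t-z|\,dN_v(t)$ holds for all $z\in\C$; see \cite{DF}.

We use the following facts from \cite{Av}. The function
$\varepsilon\mapsto L_\varepsilon(z)$ is convex and piecewise affine with
slopes in $2\pi\Z$, and it is even when $z$ is real. If $E\in\sigma(H_v)$ and
$L_0(E)>0$, its right slope at $\varepsilon=0$ is positive.

An energy $E\in\sigma(H_v)$ is \emph{critical} if $L_0(E)=0$ and the right
slope at $0$ is positive. It is of \emph{Type~I} \cite{GJY} if the first
positive slope of $L_\varepsilon(E)$ on $\varepsilon\geq0$ equals $2\pi$.

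\begin{theorem}[\cite{LXZ}; {\cite[Theorem~1.1]{Li}}, {\cite[Theorem~1.1]{Ge}}]\label{thm:quoted}
Let $\alpha$ be irrational and $v\in C^\omega(\T,\R)$. If
$E\in\sigma(H_v)$ is of Type~I, is not critical, and satisfies
$N_v(E)\in\Z+\alpha\Z$, then $E$ is an endpoint of a component of
$\R\setminus\sigma(H_v)$.
\end{theorem}

\section{Center reduction}
Fix $\lambda\neq0$ and put
\[
M=3+2|\lambda|,\qquad s=10(M+3)\max\{1,|\lambda|^{-1}\},\qquad
r=4(M+4|\lambda|s)+2s,\qquad \rho=\log r .
\]
For $\delta>0$, let $\mathcal U_\delta$ be the set of self-adjoint $a\in\A$
such that $\|a-(h_\lambda-E)\|_\rho\leq\delta$ for some $E\in[-M,M]$.

\begin{theorem}\label{thm:reduction}
There is $0<\delta\leq1/(100r)$, depending only on $\lambda$, such that for
every irrational $\alpha$ there is a $\|\cdot\|_\rho$-continuous function
$\Lambda:\mathcal U_\delta\to\R$ with the following properties.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
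\item For each $a\in\mathcal U_\delta$ there is $v\in C^\omega(\T,\R)$ with
$N_a\approx N_v$. If $0\in\sigma(H_v)$, then $0$ is a Type~I energy of
$H_v$, and it is critical if and only if $\Lambda(a)=0$.
\item If $\F a=a$, then $\Lambda(a)=0$.
\item If $|\lambda|\neq1$, then $\Lambda$ has no zero.
\end{enumerate}
\end{theorem}

For a function $u$ put $|u|_*=\sum_k|\widehat u_k|(2s)^{|k|}$. Let $\B$ be
the Banach $*$-algebra of series $y=\sum_jy_jU^j$, with functions $y_j$ as
coefficients, such that
\[
\|y\|=\sum_j|y_j|_*\,r^{|j|}<\infty .
\]
Then $\|y\|_{\A}\leq\|y\|\leq\|y\|_\rho$. We call $y$ \emph{tridiagonal} if
$y_j=0$ for $|j|\geq2$. Define $\varepsilon_1<\varepsilon_2$ by
$e^{2\pi\varepsilon_1}=s$ and $e^{2\pi\varepsilon_2}=2s$. The norm $|u|_*$
bounds $u$ on the strip $|\Im x|\leq\varepsilon_2$.

In the rest of this section $\delta\leq1/(100r)$ and
$a\in\mathcal U_\delta$. We write
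\[
h=h_\lambda-E=U+b_0+U^{-1},\qquad b_0=2\lambda\cos2\pi x-E,\qquad
\|a-h\|\leq\delta .
\]
Note that $|b_0|_*\leq r/4$ and $\|h\|\leq3r$.

\begin{lemma}\label{lem:jacobi}
There is $g\in\B$ with $\|g-1\|\leq\delta$ such that
\[
g^*ag=J:=cU+b+U^{-1}\tilde c,\qquad \tilde c(x)=\overline{c(\bar x)},
\]
where $b$ is real on $\T$, $|c-1|_*\leq\frac1{10}$ and
$|b-b_0|_*\leq\frac1{10}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cut} there is a linear map $\K$ on $\B$, of norm at
most one, such that $y-h\K y$ is tridiagonal for every $y$. For $g=1+X$ we
have
\[
g^*ag=h+hX+X^*h+\Phi(X),\qquad \Phi(X)=X^*hX+(1+X)^*(a-h)(1+X).
\]
The element $\Phi(X)$ is self-adjoint. On the ball $\|X\|\leq\delta$,
\[
\|\Phi(X)\|\leq3r\delta^2+(1+\delta)^2\delta\leq2\delta,\qquad
\|\Phi(X)-\Phi(X')\|\leq(6r+4)\delta\|X-X'\| .
\]
Thus $X\mapsto-\frac12\K\Phi(X)$ is a contraction of this ball. At its fixed
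point, with $\Phi=\Phi(X)$,
\[
g^*ag=h+\tfrac12(\Phi-h\K\Phi)+\tfrac12(\Phi-h\K\Phi)^* .
\]
This element is self-adjoint and tridiagonal, and
$\|g^*ag-h\|\leq(6r+2)\delta\leq\frac1{10}$.
\end{proof}

Let $p=\sqrt{c\tilde c}$, with the principal branch. It is holomorphic in
$|\Im x|<\varepsilon_2$, satisfies $|p^2-1|\leq\frac14$ on the closed strip,
and equals $|c|$ on $\T$. Put
\[
J_0=pU+b+p^-U^{-1},\qquad
A=\frac1p\begin{pmatrix}-b&-1\\p^2&0\end{pmatrix}.
\]
The operators $\pi_xJ$ and $\pi_xJ_0$ are conjugate by a diagonal unitary.
Together with Lemma~\ref{lem:inertia} this gives
\begin{equation}\label{eq:aJ}
N_a\approx N_J=N_{J_0}.
\end{equation}
The matrix $A$ has determinant one. It is the transfer matrix of
$J_0\psi=0$ in the coordinates $(\psi_0,p^-\psi_{-1})$. Let
$L_\varepsilon(A)$ be the Lyapunov exponent of $A(\cdot+i\varepsilon)$; it is
even in $\varepsilon$.

We next express this exponent through $a$. Let
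$\beta_U,\beta_W:\B\to\A$ be the homomorphisms given by
$(U,W)\mapsto(sU,W)$ and $(U,W)\mapsto(U,sW)$, respectively. They have norm at most one
and preserve $\tau$. We have $\beta_Uh=sU(1+y)$ and
$\beta_Wh=\lambda sW(1+y')$ with $\|y\|_{\A},\|y'\|_{\A}\leq\frac12$. Here $y$
contains only negative powers of $U$, and $y'$ only negative powers of $W$.
In particular $\beta_Ua$ and $\beta_Wa$ have inverses of norm at most one.
Define
\begin{equation}\label{eq:Lambda}
\Lambda(a)=\D(\beta_Wa)-\D(\beta_Ua).
\end{equation}
Multiplicativity of the determinant shows that $\Lambda$ is continuous. By
\eqref{eq:triangular} it also gives $\Lambda(h)=\log|\lambda|$ and
\begin{equation}\label{eq:Lambda-close}
\bigl|\Lambda(a)-\log|\lambda|\bigr|\leq-2\log(1-\delta)\leq4\delta .
\end{equation}

\begin{lemma}\label{lem:exponent}
$L_\varepsilon(A)=2\pi\varepsilon+\Lambda(a)$ for
$\varepsilon_1\leq\varepsilon\leq\varepsilon_2$.
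\end{lemma}

\begin{proof}
On the strip $\Omega=\{x:s\leq|\e(x)|\leq2s\}$ we have
$|b-\lambda\e(x)|\leq M+2$, and hence $|b|\geq10$. The map
$d\mapsto b-(p^2/d)^-$ is a contraction on the set of functions that are
continuous on $\Omega$, holomorphic inside, and satisfy $|d-b|\leq1$. Let $d$
be its fixed point. Then
\[
A\begin{pmatrix}1\\-(p^2/d)^-\end{pmatrix}
=-\frac dp\begin{pmatrix}1\\-p^2/d\end{pmatrix},\qquad |d/p|>1,
\]
so $L_\varepsilon(A)=\int_\T\log|(d/p)(x-i\varepsilon)|\,dx$. Since
$|d-\lambda\e(x)|\leq M+3\leq|\lambda\e(x)|/10$, the function
$d/(\lambda\e(x))$ has a periodic holomorphic logarithm on $\Omega$. So does
$p$, on all of $|\Im x|\leq\varepsilon_2$. Hence
$L_\varepsilon(A)-2\pi\varepsilon$ is constant on
$[\varepsilon_1,\varepsilon_2]$, with value
\begin{equation}\label{eq:constant}
\int_\T\log|d(x-i\varepsilon_1)|\,dx-\int_\T\log p\,dx-\log s .
\end{equation}

Both $\D(\beta_Ug)$ and $\D(\beta_Wg)$ equal $\Re\tau(\log g)$, and likewise
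for $g^*$. Therefore $\Lambda(a)=\D(\beta_WJ)-\D(\beta_UJ)$. Now
$\beta_UJ=scU(1+y)$, where $\|y\|_{\A}\leq4M/s<1$ and $y$ contains only negative
powers of $U$. Thus $\D(\beta_UJ)=\log s+\int\log p$. With all functions
evaluated at $x-i\varepsilon_1$, the equation for $d$ gives
\[
\beta_WJ=(1+U^{-1}\tilde c\,d^{-1})\,d\,(1+d^{-1}cU).
\]
By \eqref{eq:triangular}, $\D(\beta_WJ)=\int\log|d(x-i\varepsilon_1)|\,dx$. So
$\Lambda(a)$ equals \eqref{eq:constant}.
\end{proof}

It remains to remove the coefficient $p$. A diagonal congruence alone would
require solving $\zeta+\zeta^+=\log p$, which may be impossible for Liouville
$\alpha$. We solve this equation only for a trigonometric polynomial and absorb
the remainder by a first-order substitution. The argument is in the spirit of
the local reduction to Schr\"odinger form in \cite{AJ2}.

\begin{lemma}\label{lem:schrodinger}
There is $v$, holomorphic in $|\Im x|<\varepsilon_2$ and real on $\T$, such
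that $N_{J_0}\approx N_v$ and $L_\varepsilon(0)=L_\varepsilon(A)$ for
$|\varepsilon|<\varepsilon_2$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the real Banach algebra of periodic functions that are
holomorphic in $|\Im x|<\varepsilon_2$, continuous up to the boundary, and
real on $\T$, with the supremum norm. Real trigonometric polynomials are dense
in it. The function $b$ has no zeros on the boundary, so $b\mathcal H$ is closed
and of finite codimension. Choose a finite-dimensional space $\mathcal P$ of
real trigonometric polynomials with $b\mathcal H+\mathcal P=\mathcal H$.

For small $y\in\mathcal H$ put
\[
\Gamma=1-yb+(p^-)^2yy^- .
\]
The map $(y,\phi)\mapsto\log\Gamma+\phi$, defined near zero in
$\mathcal H\times\mathcal P$, has the surjective derivative
$(y,\phi)\mapsto-by+\phi$ at zero. By the surjective form of the inverse
function theorem, it sends every neighborhood of zero onto a neighborhood of
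zero. Approximating $\log p^-$ by a trigonometric polynomial, we find an
arbitrarily small $y$ for which $\log p^--\log\Gamma$ is a real trigonometric
polynomial. Since $1+\e(-k\alpha)\neq0$ for all $k$, there is a real
trigonometric polynomial $\zeta$ with
\begin{equation}\label{eq:zeta}
e^{\zeta+\zeta^-}\Gamma=p^- .
\end{equation}
No bound on $\zeta$ is needed.

Set
\[
p_1=\frac p{\Gamma^+},\qquad
b_1=\frac{b-(p^2y)^-}{\Gamma}+\frac{p^2y^+}{\Gamma^+},\qquad
J_1=p_1U+b_1+p_1^-U^{-1}.
\]
By \eqref{eq:zeta}, $J_1=e^\zeta H_ve^\zeta$ with $v=e^{-2\zeta}b_1$. We claim
that
\begin{equation}\label{eq:intertwine}
J_1K=K'J_0,\qquad\text{where }K=1+pyU,\quad K'=\Gamma^{-1}+p_1y^+U .
\end{equation}
Indeed, on both sides the coefficients of $U^{-1}$, $1$, $U^2$ are
$p^-/\Gamma$, $b/\Gamma+p^2y^+/\Gamma^+$, $p_1p^+y^+$. The coefficient of $U$ on
the left is
\[
p_1+b_1py=p\Bigl(\frac{1+p^2yy^+}{\Gamma^+}+\frac{1-\Gamma}{\Gamma}\Bigr)
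=\frac{py^+b^+}{\Gamma^+}+\frac p\Gamma,
\]
which is the coefficient on the right.

Take $y$ so small that $K$ is invertible and $G=K^*K'$ satisfies
$\|G-1\|_{\A}<1$. The element $K^*J_1K=GJ_0$ is self-adjoint, so
$GJ_0=J_0G^*$. The binomial series then gives $G^{1/2}J_0=J_0(G^{1/2})^*$, and
hence
\[
K^*e^\zeta H_ve^\zeta K=G^{1/2}J_0(G^{1/2})^* .
\]
By Lemma~\ref{lem:inertia}, $N_v\approx N_{J_0}$.

Finally, \eqref{eq:intertwine} is an identity between holomorphic
coefficients. So at every phase in the strip, $\psi\mapsto e^\zeta K\psi$
sends solutions of $J_0\psi=0$ to solutions of $H_v\psi=0$. On initial data
this map is
\[
\mathcal C=\begin{pmatrix}e^\zeta&0\\0&e^{\zeta^-}\end{pmatrix}
\begin{pmatrix}1-yb&-y\\(py)^-&1/p^-\end{pmatrix}.
\]
Thus $\mathcal C^+A=S_0^v\,\mathcal C$, and $\det\mathcal C=1$ by
\eqref{eq:zeta}. The Lyapunov exponents therefore agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
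Take $v$ from Lemma~\ref{lem:schrodinger}. Then $N_a\approx N_v$ by
\eqref{eq:aJ}. By Lemma~\ref{lem:exponent}, the even convex function
$L_\varepsilon(0)$ has slope $2\pi$ on $(\varepsilon_1,\varepsilon_2)$. Its
slopes on $(0,\varepsilon_2)$ thus lie in $\{0,2\pi\}$, and
\[
L_\varepsilon(0)=\max\{L_0(0),\,2\pi\varepsilon+\Lambda(a)\},\qquad
0\leq\varepsilon<\varepsilon_2 .
\]
Suppose $0\in\sigma(H_v)$. This formula shows that $0$ is of Type~I. If
$L_0(0)>\Lambda(a)$, the right slope at $0$ vanishes. Then $L_0(0)=0$,
$\Lambda(a)<0$, and $0$ is not critical. Otherwise $L_0(0)=\Lambda(a)$ and the
right slope is $2\pi$, so $0$ is critical exactly when $\Lambda(a)=0$. This
proves (R1).

We have $\beta_W\F a=\F\beta_Ua$, as one checks on monomials. So (R2) follows
from \eqref{eq:Lambda}. If $|\lambda|\neq1$, we require in addition that
$4\delta<|\log|\lambda||$, and \eqref{eq:Lambda-close} gives (R3).
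\end{proof}

\section{Critical energies and Cantor spectrum}
For a fixed analytic potential the critical energies form a null set
\cite{AFK}. Our potential varies with the energy, so we need a statement
about one energy. Step~1 below is a pointwise form of the Kotani and
Deift--Simon argument \cite{DS}. Step~2 is modeled on the first-order
estimates for cocycles that are $L^2$-conjugate to rotations in
\cite{AK,AK2}.

\begin{proposition}\label{prop:lipschitz}
Let $v\in C^\omega(\T,\R)$. If $L_0(0)=0$ and $N_v(t)-N_v(0)=O(t)$, then
$L_\varepsilon(0)=o(\varepsilon)$. In particular, $0$ is not a critical energy.
\end{proposition}

\begin{proof}
Write $S_z=S_z^v$. For $\eta>0$, the Thouless formula gives
\begin{equation}\label{eq:Lupper}
L_0(i\eta)=\frac12\int\log\Bigl(1+\frac{\eta^2}{t^2}\Bigr)dN_v(t)
=\int_0^\infty\frac{\eta^2\,(N_v(t)-N_v(-t))}{t(t^2+\eta^2)}\,dt\leq C\eta .
\end{equation}

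\emph{Step 1: conjugacy to rotations.}
Consider a strip around $\T$ on which $|\Im v|\leq\eta/2$. There the maps
$m\mapsto i\eta-v(x)-1/m$ preserve the upper half-plane, and a composition of
two of them sends it into a fixed compact subset. Iteration yields a
holomorphic function $m$ on the strip with $\Im m>0$ and
\[
S_{i\eta}\,\xi=m\,\xi^+,\qquad \xi=(m,1)^\top .
\]
On $\T$ put
\[
\theta=\frac{\Im m}{|m|^2\,\Im m^+}=1-\frac\eta{\Im m^+}\in(0,1).
\]
Then $2\int\log|m|=-\int\log\theta>0$. It follows that
$L_\varepsilon(i\eta)=\Re\int\log m(x+i\varepsilon)\,dx$ for small
$|\varepsilon|$, and this does not depend on $\varepsilon$. Moreover, by
Jensen's inequality,
\begin{equation}\label{eq:kotani}
2L_0(i\eta)\geq\int(1-\theta)=\eta\int\frac1{\Im m}\geq\eta e^{-L_0(i\eta)} .
\end{equation}
A convex function that is constant near $0$ has its minimum there. Hence, for
small $\eta$ and every $\varepsilon$ in the strip of analyticity of $v$,
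\begin{equation}\label{eq:Llower}
L_\varepsilon(i\eta)\geq L_0(i\eta)\geq\eta/4 .
\end{equation}

Let $G_\eta=\theta\,\xi\xi^*/\Im m$. Then
\[
\theta^+S_{i\eta}G_\eta S_{i\eta}^*=G_\eta^+,\qquad
\det\Re G_\eta=\theta^2,\qquad
\operatorname{tr}G_\eta\leq\frac1{\Im m^+}+\frac1{\Im m},
\]
where the real part is taken entrywise. By \eqref{eq:Lupper} and
\eqref{eq:kotani}, $G_\eta$ is bounded in $L^1$ and $\theta\to1$ in $L^1$ as
$\eta\to0$. Therefore $S_0G_\eta S_0^\top-G_\eta^+\to0$ in measure. Choose a
sequence $\eta\to0$ along which both convergences hold almost everywhere.

By Koml\'os' theorem \cite{Ko}, an $L^1$-bounded sequence has a subsequence
whose Ces\`aro means converge almost everywhere to an $L^1$ function. Apply
this to $\Re G_\eta$. The limit $G\geq0$ satisfies $S_0GS_0^\top=G^+$. Also
$\det G\geq1$, because $\sqrt{\det}$ is concave on nonnegative $2\times2$
matrices. With $Z=(G/\sqrt{\det G})^{1/2}$ we obtain
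\[
O:=(Z^+)^{-1}S_0Z\in\mathrm{SO}(2),\qquad \|Z\|=\|Z^{-1}\|\in L^2(\T).
\]

\emph{Step 2: first-order perturbations.}
Adding a function $w$ to the upper left entry of $S_0$ replaces $O$ by
$O(1+wY)$, where
\[
Y=Z^{-1}\begin{pmatrix}0&0\\-1&0\end{pmatrix}Z\in L^1(\T,\mathfrak{sl}(2,\R)).
\]
Denote the Lyapunov exponent of the perturbed cocycle by $\mathcal L(w)$. Let
$O_j$ be the iterates of $O$. For real continuous $w$, the mean ergodic theorem
shows that
\[
Y_{w,n}(x)=\frac1n\sum_{j=0}^{n-1}O_j(x)^{-1}(wY)(x+j\alpha)O_j(x)
\]
converges in $L^1$ to a function $Y_w$. It is linear in $w$ and satisfies
$Y_w^+=OY_wO^{-1}$. By ergodicity, the $\mathrm{SO}(2)$-conjugacy class of
$Y_w(x)$ is almost everywhere constant. So is $q(w)=\det Y_w(x)$. We claim that
\begin{equation}\label{eq:claim}
q(w)\leq0,\quad \|w_t-itw\|_\infty=o(t)\quad\Longrightarrow\quad
\mathcal L(w_t)=o(t)\quad\text{as }t\downarrow0 .
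\end{equation}

For fixed $n$, the exponent $\mathcal L(w_t)$ is at most the integral of
\[
\frac1n\log\Bigl\|\prod_{j=n-1}^{0}
\bigl(1+O_j(x)^{-1}(w_tY)(x+j\alpha)O_j(x)\bigr)\Bigr\| .
\]
After division by $t$, this is bounded above by a fixed integrable function.
It converges pointwise to $\|Y_{w,n}(x)^{\mathrm a}\|$, where
$X^{\mathrm a}=(X-X^\top)/2$. Letting first $t\to0$ and then $n\to\infty$ gives
\begin{equation}\label{eq:antisym}
\limsup_{t\downarrow0}\mathcal L(w_t)/t\leq\int\|Y_w^{\mathrm a}\| .
\end{equation}
This proves \eqref{eq:claim} if $Y_w=0$. Otherwise write
$Y_w(x)=R(x)Y_*R(x)^{-1}$ with $R(x)\in\mathrm{SO}(2)$ and $Y_*\neq0$ constant.
Since $\det Y_*\leq0$, the matrix $Y_*$ has real eigenvalues, and $R(x)$ is
determined up to sign. Moreover $Y_*$ is diagonalizable over $\R$ or nilpotent.
By polar decomposition, there is a positive definite $P_*$ for which
$(P_*Y_*P_*^{-1})^{\mathrm a}$ is as small as we wish. The function
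$P=RP_*R^{-1}$ is measurable, bounded together with its inverse, and satisfies
$P^+O=OP$. Replacing $Z$ by $ZP^{-1}$ leaves $O$ unchanged and replaces $Y_w$
by $PY_wP^{-1}$. So the right side of \eqref{eq:antisym} can be made
arbitrarily small, and \eqref{eq:claim} follows.

\emph{Step 3: translation of the phase.}
Suppose $q(v')>0$. Fix an $x$ at which
$q(1-\mu v')=\det(Y_1(x)-\mu Y_{v'}(x))$ for all real $\mu$ and
$\det Y_{v'}(x)>0$. Almost every $x$ will do, since the determinant is a
quadratic polynomial in $\mu$. The upper right entry of $Y_{v'}(x)$ is nonzero.
So for some real $\mu$ the traceless matrix $Y_1(x)-\mu Y_{v'}(x)$ is
triangular, and $q(1-\mu v')\leq0$. The matrix $S_{it}(\cdot+i\mu t)$ arises
from $S_0$ by the perturbation $it(1-\mu v')+O(t^2)$. Thus \eqref{eq:claim}
gives $L_{\mu t}(it)=o(t)$, contradicting \eqref{eq:Llower}.

Hence $q(-v')=q(v')\leq0$. Now \eqref{eq:claim}, applied to $S_0(\cdot+it)$,
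gives $L_t(0)=o(t)$.
\end{proof}

From now on $\rho$ and $\delta$ are those of Theorem~\ref{thm:reduction}.

\begin{theorem}\label{thm:family}
Let $a(E)$, $|E|\leq M$, be a $\|\cdot\|_\rho$-continuous family of
self-adjoint elements of $\A$. Assume that, for some $C\geq1$,
\[
\|a(E)-(h_\lambda-E)\|_\rho\leq\delta,\qquad
E'-E\leq a(E)-a(E')\leq C(E'-E)\quad\text{for }E<E'.
\]
Put $N(E)=N_{a(E)}(0)$ and $\Sigma=\{E:a(E)\text{ is not invertible}\}$. Then
$\Sigma$ is a Cantor set, and each $N_{a(E)}$ is continuous at $0$. If
$\F a(E)=a(E)$ for all $E$, then $\Sigma$ has measure zero. If $|\lambda|\neq1$,
every element of $(\Z+\alpha\Z)\cap(0,1)$ is the value of $N$ on a gap of
$\Sigma$.
\end{theorem}

\begin{proof}
Since $\|h_\lambda\|_{\A}\leq M-1$, the elements $a(-M)$ and $-a(M)$ are
positive and invertible. So $N(-M)=0$, $N(M)=1$, and $\Sigma$ is a compact subset
of $(-M,M)$. For $|E|<M$, let $v_E$ be the potential that (R1) assigns to
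$a(E)$. Lemma~\ref{lem:inertia} and the monotonicity assumption show that $N$ is
nondecreasing and
\begin{equation}\label{eq:germs}
N(E+\cdot)\approx N_{a(E)}\approx N_{v_E}.
\end{equation}
As $N_{v_E}$ is continuous, $N_{a(E)}$ is continuous at $0$ and $N$ is
continuous. Also, $E\in\Sigma$ if and only if $0\in\sigma(H_{v_E})$, if and only
if $N$ is not constant near $E$. Thus $\Sigma$ is the support of the nonatomic
probability measure $dN$. It is nonempty and has no isolated points.

Let $\Sigma^{\rm c}=\{E\in\Sigma:\Lambda(a(E))=0\}$, a closed set. For
$E\in\Sigma^{\rm c}$, the energy $0$ is critical for $v_E$. By
Proposition~\ref{prop:lipschitz} and \eqref{eq:germs}, $N$ has no finite
derivative at $E$. A monotone function is differentiable almost everywhere, so
$\Sigma^{\rm c}$ has measure zero. In the symmetric case
$\Sigma=\Sigma^{\rm c}$ by (R2), and $\Sigma$ is a Cantor set of measure zero.

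Now let $E\in\Sigma\setminus\Sigma^{\rm c}$ satisfy $N(E)\in\Z+\alpha\Z$. By
(R1), Theorem~\ref{thm:quoted} applies to $v_E$ at the energy $0$. By
\eqref{eq:germs}, $N$ is constant on a one-sided neighborhood of $E$. If
$|\lambda|\neq1$, then $\Sigma^{\rm c}$ is empty by (R3). Since $N$ takes every
value in $(0,1)$, the last assertion follows.

Finally, suppose that $\Sigma$ contains an open interval $I$. Then $N$ is
strictly increasing on $I$, so the points with $N(E)\in\Z+\alpha\Z$ are dense in
$I$. By the previous paragraph they all lie in $\Sigma^{\rm c}$. Hence
$I\subset\Sigma^{\rm c}$, which is impossible for a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Apply Theorem~\ref{thm:family} to $a(E)=\operatorname{Op}_\alpha(\mathcal E)-E$.
\end{proof}

\section{Landau bands}
We recall the standard separation into cyclotron and guiding center
variables; see \cite{Be,HS2}. Let $(\Pi_1,\Pi_2)=-i\nabla-\mathbf A$, and put
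$X_1=x_1+\Pi_2/B$, $X_2=x_2-\Pi_1/B$. Then $[\Pi_1,\Pi_2]=iB$,
$[X_1,X_2]=-i/B$, and the two pairs commute. Accordingly
\[
L^2(\R^2)\cong\ell^2(\mathbb N_0)\otimes L^2(\R),\qquad
H_0:=\Pi_1^2+\Pi_2^2=B(2\mathcal N+1)\otimes1,
\]
where $\mathcal N$ is the number operator, with orthonormal eigenvectors
$\varphi_m$. The unitaries $U=\e(X_1)$ and $W=\e(X_2)$ satisfy
$UW=\e(\alpha)WU$ with $\alpha=2\pi/B$. They represent $\A$ on $L^2(\R)$ as
$\int^\oplus_{[0,\alpha)}\pi_x\,dx$, and
\[
V=\sum_k\widehat V_k\,D_k\otimes T_k,\qquad D_k=\e\bigl(k\cdot(x-X)\bigr).
\]
The unitaries $D_k$, $k\in\R^2$, are the Weyl operators of the oscillator.
The product $D_kD_{k'}$ equals $D_{k+k'}$ times a smooth scalar phase, and
conjugation by $e^{i\vartheta\mathcal N}$ rotates $k$ through the angle
$\vartheta$. Their diagonal entries are
\[
\langle\varphi_n,D_k\varphi_n\rangle=\ell_n(\pi\alpha|k|^2),\qquad
\ell_n(u)=e^{-u/2}\mathrm L_n(u),
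\]
where $\mathrm L_n$ is the Laguerre polynomial. In particular $|\ell_n|\leq1$.

Fix $n$. Let $P$ be the projection onto the $n$-th Landau level, $Q=1-P$, and
\[
\Xi=Q\,|2B(\mathcal N-n)|^{-1/2},\qquad t_n=\kappa\,\ell_n(\pi\alpha).
\]
Series $\sum_kC_k\otimes T_k$ with bounded operator coefficients form a Banach
algebra under the norm $\sum_k\|C_k\|e^{\rho|k|_1}$, again denoted by
$\|\cdot\|_\rho$. Put
\[
\gamma_0=|\kappa|\sum_k|\widehat f_k|\,|\ell_n(\pi\alpha|k|^2)|\,e^{\rho|k|_1},
\qquad \gamma_1=\|\Xi V\Xi\|_\rho,\qquad \gamma_2=\|\Xi VP\|_\rho .
\]

\begin{proposition}\label{prop:criterion}
The conclusions of Theorem~\ref{thm:landau}, including \textup{(i)} and
\textup{(ii)}, hold for $\Sigma_n$ provided that
\begin{equation}\label{eq:criterion}
0<M|t_n|\leq B,\qquad \gamma_1\leq\tfrac14,\qquad
\gamma_0+4\gamma_2^2\leq\delta|t_n| .
\end{equation}
\end{proposition}

\begin{proof}
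For $z\in[-B,B]$ put $H_z=H-(2n+1)B-z$. On $\operatorname{Ran}Q$ we have
$(2B(\mathcal N-n)-z)^{-1}=\Xi\Theta_z\Xi$, where $\Theta_z$ is a function of
$\mathcal N$, continuous in $z$, with $\|\Theta_z\|\leq2$. Since
$\gamma_1\leq\frac14$, the operator $QH_zQ$ is invertible on
$\operatorname{Ran}Q$, with inverse
\[
G_z=\Xi\,(1+\Theta_z\Xi V\Xi)^{-1}\Theta_z\,\Xi .
\]
The Schur complement $F(z)=PVP-z-PVG_zVP$ is thus a self-adjoint element of
$\A$, continuous in $z$ for $\|\cdot\|_\rho$. It satisfies
\[
\|F(z)-(t_nh_\lambda-z)\|_\rho\leq\gamma_0+4\gamma_2^2\leq\delta|t_n|,
\qquad -F'(z)=1+PVG_z^2VP .
\]
In particular $1\leq-F'(z)\leq C$ for some constant $C$. Furthermore,
\begin{equation}\label{eq:schur}
H_z=(1+G_zVP)^*\bigl(F(z)\oplus QH_zQ\bigr)(1+G_zVP),
\end{equation}
and $1+G_zVP$ is invertible and preserves the domain of $H$. So $H_z$ is
invertible, or injective, exactly when $F(z)$ is.

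If $t_n<0$, we use $-U,-W$ as generators. This changes the sign of $h_\lambda$
and affects neither the norms nor $\F$. We may therefore assume $t_n>0$. The
element $F(z)$ is invertible for $Mt_n\leq|z|\leq B$, and
Theorem~\ref{thm:family} applies to $a(E)=F(t_nE)/t_n$. Hence
\[
\Sigma_n=(2n+1)B+t_n\Sigma
\]
is a Cantor set. Since $N_{F(z)}$ is continuous at $0$, the operator
$\pi_xF(z)$ is injective for almost every $x$. So $F(z)$ is injective on
$L^2(\R)$, and $\Sigma_n$ contains no eigenvalue.

Suppose that $V$ is invariant under rotation by $\pi/2$. For the appropriate
sign, the automorphism $\operatorname{Ad}(e^{\pm i\pi\mathcal N/2})\otimes\F$
sends $D_k\otimes T_k$ to $D_{k'}\otimes T_{k'}$ with $k'=(-k_2,k_1)$. It fixes
$V$, $P$, $\Xi$ and $\Theta_z$. Therefore $\F F(z)=F(z)$, and (i) follows from
Theorem~\ref{thm:family}.

For (ii), recall that $N_H$ is defined by the trace per unit area, which is
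$\frac B{2\pi}\operatorname{Tr}\otimes\tau$. The operator $QH_zQ$ stays
invertible when $V$ is multiplied by a factor in $[0,1]$. So its negative
spectral projection has $\operatorname{Tr}\otimes\tau$ equal to $n$, as for
$V=0$. The argument of Lemma~\ref{lem:inertia}, applied to \eqref{eq:schur}, gives
\[
N_H\bigl((2n+1)B+z\bigr)=\frac B{2\pi}\bigl(n+N_{F(z)}(0)\bigr).
\]
This lies in $\Z+\frac B{2\pi}\Z$ exactly when $N_{F(z)}(0)\in\Z+\alpha\Z$. Now
(ii) follows from Theorem~\ref{thm:family}.
\end{proof}

For high bands the potential need not be small compared with $B$. The gain
comes instead from the decay of the matrix elements of $D_k$; estimates of this
kind for compactly supported potentials appear in \cite{KP}. We use the
classical asymptotic formula \cite[\S8.22]{Sz}: for fixed $u_0$,
\begin{equation}\label{eq:laguerre}
\ell_n(u)=\frac{\cos(2\sqrt{nu}-\pi/4)+O((nu)^{-1/2})}{\sqrt\pi\,(nu)^{1/4}}
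\qquad\text{uniformly for }\tfrac1n\leq u\leq u_0 .
\end{equation}

\begin{lemma}\label{lem:high}
Let $f=0$ and fix $\kappa,\lambda,B$. Then $\gamma_1\to0$ and
$\gamma_2^2=o(n^{-1/4})$ as $n\to\infty$.
\end{lemma}

\begin{proof}
It suffices to estimate $\Xi D_k\Xi$ and $\Xi D_kP$ for $|k|=1$. Put
$d_{mn}=\langle\varphi_m,D_k\varphi_n\rangle$. For $|\vartheta|\leq\pi$,
\[
\phi_n(\vartheta):=\sum_m|d_{mn}|^2e^{i\vartheta(m-n)}
=\langle\varphi_n,D_{-k}\,e^{i\vartheta\mathcal N}D_ke^{-i\vartheta\mathcal N}\varphi_n\rangle
=\chi(\vartheta)\,\ell_n\bigl(4\pi\alpha\sin^2\tfrac\vartheta2\bigr),
\]
where $\chi$ is smooth, unimodular and independent of $n$. By
\eqref{eq:laguerre} and $|\ell_n|\leq1$,
\begin{equation}\label{eq:dominate}
n^{1/4}|\phi_n(\vartheta)|\leq C|\vartheta|^{-1/2}.
\end{equation}

Taking Fourier coefficients gives $|d_{mn}|^2\leq Cn^{-1/4}$ for all $m\geq0$
and $n\geq1$. Split $\Xi=\Xi'+\Xi''$, where $\Xi'$ acts on the levels with
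$|m-n|\leq R$. For fixed $R$, the matrix $\Xi'D_k\Xi'$ has bounded size and its
entries tend to zero. On the other hand, $\|\Xi\|\leq(2B)^{-1/2}$ and
$\|\Xi''\|\leq(2BR)^{-1/2}$. Letting $n\to\infty$ and then $R\to\infty$ shows
that $\|\Xi D_k\Xi\|\to0$.

The function $-2\log|2\sin\frac\vartheta2|$ has mean zero and Fourier
coefficients $1/|j|$ for $j\neq0$. Hence
\[
2B\,\|\Xi D_kP\|^2=\sum_{m\neq n}\frac{|d_{mn}|^2}{|m-n|}
=-\frac1\pi\int_{-\pi}^\pi\phi_n(\vartheta)\log\bigl|2\sin\tfrac\vartheta2\bigr|\,d\vartheta .
\]
Multiply by $n^{1/4}$. By \eqref{eq:dominate}, small neighborhoods of $0$ and
$\pm\pi$ contribute an arbitrarily small amount, uniformly in $n$. Outside them,
\eqref{eq:laguerre} shows that $n^{1/4}\phi_n$ is a fixed smooth function times
\[
\cos\bigl(4\sqrt{\pi\alpha n}\,|\sin\tfrac\vartheta2|-\tfrac\pi4\bigr),
\]
up to a uniform error $o(1)$. That part of the integral tends to zero by the
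Riemann--Lebesgue lemma in the variable $\sin\frac\vartheta2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:landau}}
We verify \eqref{eq:criterion} in each case.

(a) Fix $\epsilon>0$ and consider the integers $n$ with
$|\cos(2\sqrt{\pi\alpha n}-\pi/4)|\geq\epsilon$. For large such $n$,
\eqref{eq:laguerre} bounds $|t_n|$ above and below by positive multiples of
$n^{-1/4}$. Since $\gamma_0=0$, Lemma~\ref{lem:high} shows that
\eqref{eq:criterion} holds for all but finitely many of them. The sequence
$2\sqrt{\pi\alpha n}$ is equidistributed modulo $2\pi$. So the set of $n$ for
which \eqref{eq:criterion} fails has upper density $O(\epsilon)$ for every
$\epsilon$, and therefore density zero.

In the other two cases we use the bounds
\[
|t_n|\leq|\kappa|,\qquad\gamma_1\leq\frac{\|V\|_\rho}{2B},\qquad
\gamma_2^2\leq\frac{\|V\|_\rho^2}{2B}.
\]

(b) Here $\gamma_0\leq\delta|\kappa|/2$. As $B\to\infty$ we have
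$t_n\to\kappa$ and $\gamma_1,\gamma_2\to0$, uniformly in $f$. So
\eqref{eq:criterion} holds for all large $B$. This step uses that $\delta$ does
not depend on $\alpha$.

(c) We have $\ell_0(u)=e^{-u/2}$ and $\pi\alpha/2=\pi^2/B$. Since $|k|^2\geq2$
whenever $\widehat f_k\neq0$,
\[
|t_0|=|\kappa|e^{-\pi^2/B},\qquad
\gamma_0\leq|\kappa|e^{-2\pi^2/B}\|f\|_\rho\leq\tfrac12\delta|t_0| .
\]
Also $\gamma_1=O(|\kappa|)$ and $\gamma_2^2=O(\kappa^2)$, with constants depending
only on $B$ and $\lambda$. So \eqref{eq:criterion} holds for small $|\kappa|$.
\qed

\appendix
\section{Resolvent factorization}
We keep the notation of Section~3, so that $h=U+b_0+U^{-1}$ with
$|b_0|_*\leq r/4$. Let $\B_\pm$ be the Banach algebras of formal series
$y=\sum_jy_jU^j$ with the norms
\[
\|y\|_\pm=\sum_j|y_j|_*\,r^{\pm j}.
\]
They correspond to the two exponential shifts $U\mapsto r^{\pm1}U$. Both contain
$\B$, and $\|y\|_\pm\leq\|y\|$. We write $[y]_{\geq j}$ and $[y]_{\leq j}$ for the
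parts of $y$ of degree at least $j$ and at most $j$ in $U$. The following is the
form of \cite[Proposition~A.1]{Li} that we need.

\begin{proposition}\label{prop:cut}
The element $h$ has inverses $R_\pm$ in $\B_\pm$. The map
\[
\K y=[R_+y]_{\geq1}+[R_-y]_{\leq-1}
\]
satisfies $\|\K y\|\leq\frac4r\|y\|$, and $y-h\K y$ is tridiagonal for every
$y\in\B$.
\end{proposition}

\begin{proof}
We have $h=U^{\pm1}(1+U^{\mp1}b_0+U^{\mp2})$ and
\[
\|U^{\mp1}b_0+U^{\mp2}\|_\pm\leq\tfrac14+r^{-2}\leq\tfrac12 .
\]
The Neumann series gives $R_\pm$, with $\|R_\pm\|_\pm\leq2/r$. The norm
$\|\cdot\|$ agrees with $\|\cdot\|_+$ on series of positive degrees and with
$\|\cdot\|_-$ on series of negative degrees. This proves the bound on $\K$.

Since $y=hR_+y$ in $\B_+$,
\[
y-h\K y=h\,[R_+y]_{\leq0}-h\,[R_-y]_{\leq-1},
\]
and the right side contains only degrees at most $1$. Since $y=hR_-y$ in $\B_-$,
we also have
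\[
y-h\K y=h\,[R_-y]_{\geq0}-h\,[R_+y]_{\geq1},
\]
which contains only degrees at least $-1$.
\end{proof}

\end{document}
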